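\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ex}{ex}

\title{Arbitrarily large unavoidable sets in a fixed dimension\\ in Euclidean Ramsey theory}
\author{Claude}
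\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1975, Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus asked whether, for each $n$, every sufficiently large finite set $K\subset\E^n$ is avoided by some two-coloring of $\E^n$. Results of Conlon and Fox, sharpened by Currier, Mody, Xie and Zhang, give such a coloring when $|K|$ is large compared with the logarithm of the aspect ratio of $K$. We show that the answer is negative in all sufficiently large dimensions. There is a fixed $n$ and there are arbitrarily large finite sets $K\subset \E^n$ such that every two-coloring of $\E^n$ contains a monochromatic congruent copy of $K$. The colorings are not assumed to be measurable.
\end{abstract}

\section{Introduction}

Let $\E^n$ be $n$-dimensional Euclidean space, and let $\ell_m$ consist of $m$ collinear points with unit gaps. The notation $\E^n\to(S_1,S_2)$ means that each red/blue coloring of $\E^n$ has a red congruent copy of $S_1$ or a blue congruent copy of $S_2$. We abbreviate $\E^n\to(K,K)$ to $\E^n\xrightarrow{2}K$. A set is $1$-separated if no two of its points are at distance less than $1$.

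The study of these relations goes back to Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{E73,E75}. Here is some of what is known about the symmetric relation.
\begin{itemize}
\item $\E^3\xrightarrow{2}K$ for every three-point set $K$, while $\E^n\xrightarrow{2}\ell_6$ fails for every $n$ \cite{E73}.
\item $\E^4\xrightarrow{2}K$ when $K$ is a square (Cantwell \cite{Ca}).
\item $\E^2\xrightarrow{2}\ell_3$ (Currier, Moore and Yip \cite{CMY}) and $\E^4\xrightarrow{2}\ell_4$ (Hoff, Hu and Liu \cite{HHL}).
\end{itemize}
Larger examples, such as simplices and boxes, are known only in a dimension that grows with the number of points. Erd\H{o}s et al.\ \cite{E75} asked whether this is necessary (see also \cite[Section 3]{CF}): \emph{given $n$, is there an $m$ such that $\E^n\xrightarrow{2}K$ fails for every $m$-point set $K\subset\E^n$?}

Conlon and Fox \cite{CF} proved that $\E^n\not\to(\ell_2,K)$ if $K$ is $1$-separated, has diameter at most $R-1$, and has more than $10^{4n}\log_2R$ points. Currier, Mody, Xie and Zhang \cite{CMXZ} lowered the threshold to $(6.79+o(1))^n\log R$. Any $K$ can be scaled to have minimum distance $1$, and then it contains $\ell_2$. As Conlon and Fox pointed out, removing the dependence on $R$ would therefore give a positive answer. We prove that the answer is negative.

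\begin{theorem}\label{thm:main}
There is an absolute constant $d$ with the following property. For $m\ge1$ and $P>1$, let $K_{m,P}=\{k_1,\dots,k_m\}\subset\E^d$, where
\[
k_j=P^{-2^j}(1,j,j^2,\dots,j^{d-1}).
\]
For every $m$ and all sufficiently large $P$, we have $\E^{404d}\xrightarrow{2}K_{m,P}$.
\end{theorem}

After scaling, we obtain arbitrarily large $1$-separated sets $K$ with $\E^n\to(\ell_2,K)$, for every $n\ge404d$. So the dependence on $R$ in \cite{CF,CMXZ} cannot be removed, even for the symmetric problem. We do not compute $d$, and the proof gives no bound on $P$. The question of Erd\H{o}s et al.\ is not settled here in small dimensions, in particular in the plane.

The idea is to reveal a random copy of $K_{m,P}$ one scale at a time. The conditional probability that its $j$th point is red is a martingale, and any $d$ of these martingales move independently. We show that all of them can be steered to a good outcome, unless six often make significant moves at the same time. A coloring has only a bounded amount of entropy to spread over the scales, and the $j$th point sees the scales shifted by $2^j$, so such collisions are rare.

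A non-measurable coloring need not be determined by any ordinary scale. Davies \cite{Da} and OpenAI \cite{OAI} recently overcame this difficulty for monochromatic pairs, but we need correlations of unbounded order. We show that these are governed by the Host--Kra factors \cite{HK}, and that each factor carries its own hierarchy of scales, to which the same steering applies.

Several ingredients come from elsewhere. Invariant random colorings over a countable real closed field are used in \cite{OAI,HHL}. The steering is a truncated Doob transform, and the truncation rests on inequalities of Gopalan and Yehudayoff \cite{GY}. The counting in Lemma \ref{lem:control} is related to the compression argument of Katz and Trevisan \cite{KT}. The map in Lemma \ref{lem:symbol} is modeled on Szegedy's higher order dual groups \cite{Sz} and the symbols of Green, Tao and Ziegler \cite{GTZ}.

Section \ref{sec:prelim} contains the probabilistic lemmas and the ergodic theory that we quote. Section \ref{sec:main} reduces Theorem \ref{thm:main} to two propositions, which are proved in Sections \ref{sec:small} and \ref{sec:large}.

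\section{Preliminaries and notation}\label{sec:prelim}

We write $\Ex$ for expectation, $e_l$ for the $l$th elementary symmetric polynomial, and $\varphi(t)=t\log t$. The letter $C$ denotes absolute constants, and a subscript indicates a dependence. No constant in this section depends on $m$. For $M,z\in[0,\infty)^m$ put
\[
\Psi(M,z)=\sum_{|I|=6}\ \prod_{i\in I}z_i\prod_{j\notin I}M_j .
\]
This is increasing and superadditive in $z$.

\subsection{A steering lemma for martingales}

Our goal here is Lemma \ref{lem:steer}. We begin with a product rule under limited independence.

\begin{lemma}\label{lem:trunc}
Let $\kappa,\eta>0$, let $B$ be large in terms of $\kappa,\eta$, and let $d$ be large in terms of $\kappa,\eta,B$. Suppose that $\Delta_1,\dots,\Delta_m\in[-1,1]$ are $d$-wise independent, that $\Ex\Delta_j^2\le a_j$ and $|\Ex\Delta_j|\le a_j$, and that $\sum a_j\le\kappa$. Put $W=(\sum\Delta_j)^2+\sum\Delta_j^2$. Then
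\[
\Big|\Ex\Big[1_{W\le B}\prod(1+\Delta_j)\Big]-\prod(1+\Ex\Delta_j)\Big|\le\eta\, e_6(a).
\]
\end{lemma}

\begin{proof}
Let $\phi(z)=\prod(1+z\Delta_j)=\sum E_lz^l$ and $\gamma=\max(|E_{12}|^{1/12},|E_{13}|^{1/13})$. We use three deterministic inequalities, of which the first two are essentially from \cite{GY}:
\[
\text{(a) } |E_l|\le(CW/l)^{l/2};\qquad \text{(b) } |E_l|\le(C\gamma)^l\ \text{ for } l\ge12;\qquad \text{(c) } W\le C(1+\gamma^2).
\]
For (a), which holds for all real $\Delta_j$, use $|\phi(z)|\le\exp(|z|\sqrt W+|z|^2W/2)$ and Cauchy's estimate on $|z|=\sqrt{l/W}$.

For (b), we may increase $\gamma$ slightly and assume $\gamma>0$. Take the largest $i<12$ with $|E_i|\ge\gamma^i$. Then $|E_{i+1}|\le\gamma^{i+1}$ and $|E_{i+2}|\le\gamma^{i+2}$. The polynomial $\phi^{(i)}/\phi^{(i)}(0)$ is real-rooted and has coefficients $E'_l=\binom{i+l}{i}E_{i+l}/E_i$. Its value of $W$ is $2E_1'^2-2E_2'\le C\gamma^{i+2}/|E_i|$. Applying (a) to it gives $|E_{i+l}|\le(C\gamma)^{i+l}$ for $l\ge2$.

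If (c) failed, there would be a sequence of examples with $W\to\infty$ and $\gamma^2/W\to0$. Along a subsequence, $\phi(z/\sqrt W)\to\exp(\alpha z-\beta z^2/2)$ with $\alpha^2+\beta=1$. The Taylor coefficients of the limit satisfy $c_0=1$ and $(l+1)c_{l+1}=\alpha c_l-\beta c_{l-1}$, so no two consecutive ones vanish. This contradicts $c_{12}=c_{13}=0$.

Now, for $2l\le d$, expanding the square gives
\[
\Ex E_l^2\le\sum_{u\ge l}3^ue_u(a)\le3^le^{3\kappa}e_l(a).
\]
Let $Y=E_{12}^2+E_{13}^2$ and $p=\sum_{l<t}E_l$, where $13\le t\le d/2$. Then $\Ex Y\le C_\kappa e_6(a)^2$ and $\|p\|_2\le C_\kappa$. If $B$ is large, then $W>B$ implies $Y\ge B$ by (c). Hence
\[
\Ex[1_{W>B}|p|]\le C_\kappa B^{-1/2}e_6(a).
\]
On $\{W\le B\}$ we have $\sum_{l\ge t}|E_l|\le\epsilon Y$ once $t$ is large in terms of $B$ and $\epsilon$. This follows from (b) when $\gamma$ is below a small constant, and from (a) otherwise. Finally, $|\Ex p-\prod(1+\Ex\Delta_j)|\le\sum_{l\ge t}e_l(a)\le\epsilon e_6(a)$ for large $t$. Choosing $B$, $\epsilon$ and $t$ in this order proves the lemma.
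\end{proof}

The next lemma carries out one step of the steering.

\begin{lemma}\label{lem:step}
For each $\eta>0$, the following holds for large $d$. Let $\cA_1,\dots,\cA_m$ be $d$-wise independent $\sigma$-algebras. Let $h_j\ge0$ be $\cA_j$-measurable with mean $1$, and put $a_j=\Ex\min(|h_j-1|,|h_j-1|^2)$. Then there is a function $0\le\rho\le\prod h_j$ such that $\Ex\rho\ge1-\eta e_6(a)$ and
\[
\Ex\Big[\rho\prod_{i\in I}g_i\Big]\le\prod_{i\in I}\Ex[h_ig_i]
\]
whenever $|I|=6$ and each $g_i\ge0$ is $\cA_i$-measurable.
\end{lemma}

\begin{proof}
Since $a_j\le2$, we have $720\,e_6(a)\ge(\sum a_j-10)_+^6$. So we can take $\rho=0$ unless $\sum a_j\le\kappa$, where $\kappa$ depends only on $\eta$. Put $x=\eta e_6(a)/3$, and choose $t=t(\eta)$ so that $e_{t+1}(a)\le x$.

Write $h_j=b_j+(1+\Delta_j)$ with $b_j=(h_j-2)_+$. Then $|\Delta_j|\le1$, $\Ex\Delta_j^2\le a_j$, and $p_j:=\Ex b_j=-\Ex\Delta_j\le\min(a_j,1)$. With $W$ as above, define
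\[
\rho_0=1_{W\le B}\sum_{|J|\le t}\ \prod_{j\in J}b_j\prod_{j\notin J}(1+\Delta_j)\le\prod h_j .
\]
Deleting at most $t+6$ variables changes $\sqrt W$ by at most $2(t+6)$. So $1_{W\le B}$ lies between the analogous cutoffs for the remaining variables, with thresholds $(\sqrt B\pm2(t+6))^2$. Conditionally on $t+6$ or fewer of the $\cA_j$, the others are $(d-t-6)$-wise independent and their laws are unchanged. We may thus apply Lemma \ref{lem:trunc}, with error $e^{-\kappa}x$, to the variables outside $J$ or outside $I\cup J$. Since $\sum_J\prod_{j\in J}p_j\le e^\kappa$, this gives
\[
\Ex\rho_0\ge\sum_{|J|\le t}\prod_{j\in J}p_j\prod_{j\notin J}(1-p_j)-x\ge1-2x,\qquad
\Ex\Big[\rho_0\,\Big|\bigvee_{i\in I}\cA_i\Big]\le(1+x)\prod_{i\in I}h_i .
\]
Take $\rho=\rho_0/(1+x)$.
\end{proof}

Consider filtrations $\cG^j_0\subset\dots\subset\cG^j_S$, for $1\le j\le m$, on a standard probability space. We call them \emph{$d$-wise independent} if the following holds for all $s<S$ and $|I|\le d$.
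\begin{itemize}
\item[($\star$)] Let $g_1,\dots,g_m$ be bounded, with $g_i$ being $\cG^i_{s+1}$-measurable for $i\in I$ and $g_j$ being $\cG^j_s$-measurable for $j\notin I$. If $\Ex[g_i|\cG^i_s]=0$ for some $i\in I$, then $\Ex\prod_jg_j=0$.
\end{itemize}

\begin{lemma}\label{lem:steer}
For each $\eta>0$, the following holds for large $d$. Suppose the filtrations are $d$-wise independent, and let $f_j\in[0,1]$ be $\cG^j_S$-measurable. Put
\[
\cF_s=\bigvee_j\cG^j_s,\qquad M^j_s=\Ex[f_j|\cG^j_s],\qquad \pi^j_s=\Ex[\varphi(M^j_{s+1})-\varphi(M^j_s)\,|\,\cG^j_0].
\]
Then there is a random variable $\theta\in[0,1]$ such that
\begin{enumerate}
\item[(i)] $\Ex[\theta\prod f_j\,|\,\cF_0]\ge\prod M^j_0-\eta\sum_s\Psi(M_0,\pi_s)$;
\item[(ii)] $\Ex[\theta\,\Psi(f,z)\,|\,\cF_0]\le\Psi\big(M_0,(\Ex[z_j|\cG^j_0])_j\big)$ whenever each $z_j\ge0$ is $\cG^j_S$-measurable.
\end{enumerate}
\end{lemma}

\begin{proof}
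By ($\star$), the algebras $\cG^j_{s+1}$ are $d$-wise independent given $\cF_s$, and each has the same conditional law given $\cF_s$ as given $\cG^j_s$. Apply Lemma \ref{lem:step} conditionally on $\cF_s$, with a parameter $\eta'$, to $h_j=M^j_{s+1}/M^j_s$ (read as $1$ if $M^j_s=0$). Its explicit construction gives an $\cF_{s+1}$-measurable $\rho_s$, and the costs $a^j_s$ are $\cG^j_s$-measurable. As $\min(|t-1|,|t-1|^2)\le C(\varphi(t)-t+1)$, we have $\Ex[M^j_sa^j_s|\cG^j_0]\le C\pi^j_s$.

Let $\Theta_s=\prod_jM^j_0\prod_{u<s}\rho_u$, so that $\Theta_s\le\prod_jM^j_s$. By induction on $s$, for $|I|=6$ and $\cG^i_s$-measurable $g_i\ge0$,
\[
\Ex\Big[\Theta_s\prod_{i\in I}g_i\,\Big|\,\cF_0\Big]\le\prod_{i\in I}\Ex[M^i_sg_i|\cG^i_0]\prod_{j\notin I}M^j_0 .
\]
With $g_i=a^i_s$, this gives $\Ex[\Theta_s-\Theta_{s+1}|\cF_0]\le\eta'C^6\Psi(M_0,\pi_s)$. Take $\eta'=\eta/C^6$ and $\theta=\Theta_S/\prod f_j$, with $\theta=0$ where the denominator vanishes. Then (i) follows by summing over $s$, and (ii) by taking $s=S$ and $g_i=1_{f_i>0}z_i/f_i$.
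\end{proof}

\subsection{A bound on collisions}

Let $Q=2^{m+2}$. We call the elements of $\Z_Q$ \emph{labels}, and the sets $\{c+2^j:1\le j\le m\}$, for $c\in\Z_Q$, \emph{lines}. The differences $2^i-2^j$ with $i\ne j$ are distinct modulo $Q$, so two labels lie on at most one common line.

\begin{lemma}\label{lem:coll}
Let $\cB_0\subset\dots\subset\cB_m$ be a filtration. Let $(\Pi_j)$ be a coordinatewise supermartingale in $[0,1]^{\Z_Q}$ with $\|\Pi_j\|_1\le1$. For $j\ge1$, let $\widetilde\Pi_j$ be $\cB_j$-measurable, with the same conditional law as $\Pi_j$ given $\cB_{j-1}$. Then
\[
\Ex\sum_{c\in\Z_Q}e_6\big((\widetilde\Pi_j(c+2^j))_{j}\big)\le C .
\]
\end{lemma}

\begin{proof}
We use the Garsia--Neveu inequality \cite[Chapter VI]{DM}: if $u_j\ge0$ are adapted and $\Ex[\sum_{j\ge t}u_j|\cB_t]\le\Ex[Y|\cB_t]$ for all $t$, then $\|\sum u_j\|_p\le p\|Y\|_p$ for $p\ge1$.

For a vector $z$, let $\ex(z)=\sum z_j-\max z_j$. Fix $c$ and put $z_j=\widetilde\Pi_j(c+2^j)$. Then $e_6(z)\le\ex(z)^5+\ex(z)^6$, and $\ex(z)=\sum_{j\ge2}u_j$ with $u_j=\min(z_j,\max_{i<j}z_i)$. Each $u_j$ is at most the second largest entry $z^{(2)}$ of $z$. Let $x_t$ be $\ex$ of the restriction of $\Pi_t$ to the line $c$. Treating separately the index $t$ and the index at which this restriction is largest, we get
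\[
\Ex\Big[\sum_{j\ge t}u_j\,\Big|\,\cB_t\Big]\le2\,\Ex[z^{(2)}|\cB_t]+x_t .
\]
So $\|\ex(z)\|_p\le p\|Y_c\|_p$, where $Y_c=2z^{(2)}+\max_tx_t\le3$. It suffices to prove that, for $0<\alpha\le1$,
\begin{equation}\label{eq:weak}
\sum_c\mathbf P(Y_c\ge3\alpha)\le C\alpha^{-4}.
\end{equation}

Let $L=\lceil4/\alpha\rceil$ and $\beta=\alpha/(2L)$. Call a label \emph{large} once some $\Pi_t$ or $\widetilde\Pi_t$ gives it mass at least $\beta$. At most $2/\beta$ labels become large at any one time. Given $\cB_t$, a label $r$ becomes large later with probability at most $2\Pi_t(r)/\beta$. Indeed, the maximal inequality bounds the chance that $\Pi$ reaches $\beta$ at $r$ by $\Pi_t(r)/\beta$, and up to that time $\widetilde\Pi$ has the same chance at each step. By Garsia--Neveu, the number of large labels has second moment at most $C\beta^{-2}$. So the expected number of lines with two large labels is at most $C\alpha^{-4}$.

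Any other line with $Y_c\ge3\alpha$ is at some time \emph{heavy}, meaning that its labels of $\Pi_t$-mass less than $\beta$ have total mass at least $\alpha$. List the lines in the order in which they first become heavy, at times $\tau_1\le\tau_2\le\cdots$. For $a\le L$, delete from the $a$th line the labels of the earlier lines. The remaining sets $E_a$ are disjoint, and $\Pi_{\tau_a}(E_a)\ge\alpha-L\beta=\alpha/2$. Optional stopping at each label gives $\Ex\sum_a\Pi_{\tau_a}(E_a)\le1$. Hence $L$ lines become heavy with probability at most $2/(L\alpha)\le1/2$. The same applies conditionally to each further group of $L$ lines. So the expected number of heavy lines is at most $2L$, and \eqref{eq:weak} follows.
\end{proof}

\subsection{Tools from ergodic theory}\label{sec:erg}

Let an abelian group $G$ act on a probability space $(X,\mu)$ by measure-preserving maps $T_h$. We write $\cI(G)$ for the invariant $\sigma$-algebra, and $\partial_hf=T_hf\cdot\bar f$. The cubic measures on $X^{\{0,1\}^t}$ are defined by letting $\mu^{[0]}=\mu$, and letting $\mu^{[t+1]}$ be the relatively independent square of $\mu^{[t]}$ over its invariant sets. Let $f^{[t]}=\prod_\omega f(x_\omega)$, with the factors of odd weight conjugated, and let $\|f\|_{t,G}^{2^t}=\int f^{[t]}\,d\mu^{[t]}$. We need four known facts for countable $G$ and standard $X$; see \cite{HK,Ho,TZ} for the first two.

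\begin{enumerate}
\item[(E1)] The dual functions $\Ex[\prod_{\omega\ne0}f_\omega(x_\omega)|x_0]$, taken under $\mu^{[t]}$, generate a factor $\cZ_{t-1}(G)$, and $\|f\|_{t,G}=0$ if and only if $\Ex[f|\cZ_{t-1}(G)]=0$. The seminorms increase with $t$ and decrease as $G$ grows. For $|f|,|g|\le1$, we have $\|f\|_{t,G}^{2^t}\le\|\Ex[f|\cZ_{t-1}(G)]\|_2$, and the mean over $h\in G$ of $\|T_hf\cdot g\|_{t,G}^{2^t}$ is at most $\|f\|_{t+1,G}^{2^t}$.

\item[(E2)] (The generalized von Neumann inequality.) Let $q_1,\dots,q_t$ be homomorphisms from a countable abelian group to $G$, with $q_i-q_j$ surjective for $i\ne j$. If $|f_i|\le1$, then every limit of F\o lner averages over $A$ of $\int\prod T_{q_i(A)}f_i\,d\mu$ has modulus at most $\|f_1\|_{t,G}$.

\item[(E3)] If the action is ergodic, $\cZ_s$ is an extension of $\cZ_{s-1}$ by a compact abelian group, with a cocycle of type $s$; see \cite{HK} and \cite[Proposition A.8]{JST}. Let $\Gamma_s$ be the dual of this group, written additively. Then
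\[
L^2(\cZ_s)=\bigoplus_{\chi\in\Gamma_s}L_\chi,\qquad L_\chi=\psi_\chi L^2(\cZ_{s-1}),\qquad |\psi_\chi|=1,
\]
where the $L_\chi$ are the eigenspaces of the compact group and are $G$-invariant. The type condition says that $\psi_\chi^{[s]}$ is an invariant function times a function of the $\cZ_{s-1}$-coordinates. Consequently $\psi_\chi^{[s+1]}$ is a function of the $\cZ_{s-1}$-coordinates alone. The group $\Gamma_1$ is the group of eigenvalues.

\item[(E4)] (The concatenation theorem of Tao and Ziegler \cite[Section 1.4]{TZ}.) For subgroups $G_1,G_2$ of $G$, we have $\cZ_{t-1}(G_1)\cap\cZ_{t-1}(G_2)\subset\cZ_{2t-2}(G_1+G_2)$.
\end{enumerate}
By (E1), conditioning on $\cZ_{t-1}(G_1)$ preserves measurability with respect to any invariant $\sigma$-algebra. So (E4) gives
\begin{equation}\label{eq:orth}
\|f\|_{2t-1,G_1+G_2}=0\quad\Longrightarrow\quad\Ex[f|\cZ_{t-1}(G_1)]\perp\Ex[f|\cZ_{t-1}(G_2)].
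\end{equation}

Fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$. If $\|f\|_2\le1$, the mean ergodic theorem and random sampling give, for every $L$, elements $h_1,\dots,h_L\in G$ with
\begin{equation}\label{eq:sample}
\Big\|\frac1L\sum T_{h_i}f-\Ex[f|\cI(G)]\Big\|_2\le\frac2{\sqrt L}.
\end{equation}
This bound is uniform, so projection onto invariant functions commutes with ultraproducts of actions. By induction on $t$, so do the seminorms and dual functions. In particular, an ultrapower of an ergodic action is ergodic. Facts (E1) and (E4) remain true for ultraproducts. Indeed, given countably many functions, we can close them off under algebraic operations, translations and the choices in \eqref{eq:sample} on all cubic spaces. This yields countable subgroups acting on a separable factor, with the same seminorms and dual functions.

\section{Proof of the main theorem}\label{sec:main}

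Let $\eta>0$ be a small absolute constant, to be fixed in Section \ref{sec:large}. Let $d\ge6$ be given by Lemma \ref{lem:steer}, and let $n=404d$. We may assume that $m\ge d$.

Suppose that, for arbitrarily large $P$, some two-coloring of $\E^n$ has no monochromatic copy of $K_{m,P}$. Take an ultraproduct of these colorings and restrict it to a countable real closed subfield $\cR$ containing the resulting infinite element $P$. We obtain a two-coloring of $V=\cR^n$ with no monochromatic \emph{copy}. From now on, this word means a tuple $(x+Uk_j)_{j\le m}$, where $U:\cR^d\to V$ is a linear isometry. Put
\[
\fo_r=\{t\in\cR:|t|\le CP^{-r}\text{ for some }C\in\mathbb N\},\qquad\fh=\bigcap_{r\in\Z}\fo_r,\qquad V_r=\fo_r^n,\qquad H=\fh^n .
\]
The element $P$ is transcendental, and $\fh$ is a vector space over $F=\mathbb Q(P)$.

A \emph{random field} is a family $(\xi_y)_{y\in V}$ with values in a compact subset of a Euclidean space and with translation-invariant law. We regard it as an action of $V$ on a compact metrizable space, with $\xi_y=T_y\xi_0$. Let $\cG_r=\cI(V_r)$; these $\sigma$-algebras increase with $r$. Call a function \emph{regular} if it is measurable with respect to $\bigvee_r\cG_r$. Regular functions are $H$-invariant, and the next lemma supplies a converse.

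\begin{lemma}\label{lem:enlarge}
Suppose that a random field almost surely satisfies a given closed condition on every copy. Then it extends to a random field with the same property over a larger countable real closed field, for which $\fh\ne0$ and $\Ex[\xi_0|\cI(H)]$ is regular. Coordinates of $\xi_0$ that were regular remain so.
\end{lemma}

\begin{proof}
Define the finite-dimensional laws over the ultrapower of $\cR$ as ultralimits. Stationarity and the closed condition persist. Let $f$ be a coordinate of $\xi_0$, scaled so that $|f|\le1$. The number $b_r=\|\Ex[f|\cG_r]\|_2$ is the infimum of $\|\frac1L\sum T_{h_i}f\|_2$ over finite sequences in $V_r$. It is therefore the same over every intermediate real closed field, which proves the last assertion.

For each $L$ and $r$, choose $h_1^{(r)},\dots,h_L^{(r)}\in V_r$ as in \eqref{eq:sample}. The sequences $(h_i^{(r)})_r$ define elements of the new $H$. Adjoin their coordinates, for all $f$ and $L$, together with $(P^{-r})_r$, and take the real closure. Then $\|\Ex[f|\cI(H)]\|_2\le\lim_rb_r$. As $\cG_r\subset\cI(H)$, it follows that $\Ex[f|\cI(H)]=\lim_r\Ex[f|\cG_r]$.
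\end{proof}

Let $\Sigma=\{\pi\in[0,1]^{\Z_Q}:\|\pi\|_1\le1/2\}$. A family of pairs $(M_y,\pi_y)\in[0,1]\times\Sigma$, indexed by $y\in V$, is \emph{blocking} if every copy $(y_j)$ satisfies
\begin{equation}\label{eq:block}
\prod_jM_{y_j}\le\eta\sum_{c\in\Z_Q}\Psi\big((M_{y_j})_j,(\pi_{y_j}(c+2^j))_j\big).
\end{equation}
The first of our two propositions deals with the scales in $H$, and the second with the remaining ones.

\begin{proposition}\label{prop:small}
Suppose that $\fh\ne0$, and let $H$ act ergodically on a compact metrizable space $(X,\mu)$. To each linear isometry $U:\cR^d\to V$ one can attach a coupling $\lambda_U$ of $m$ copies of $\mu$, and to each measurable $f:X\to[0,1]$ a vector $\pi(f)\in\Sigma$, so that the following hold.
\begin{enumerate}
\item[(a)] $\lambda_U$ is a limit of convex combinations of the measures $(T_{vk_1},\dots,T_{vk_m})_*\mu$, where $v$ is a matrix over $\fh$ and $U+v$ is an isometry.
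\item[(b)] The coordinates are $d$-wise independent under $\lambda_U$.
\item[(c)] If $M_j=\int f_j\,d\mu$, then $\int\bigotimes f_j\,d\lambda_U\ge\prod M_j-\eta\sum_c\Psi\big(M,(\pi(f_j)(c+2^j))_j\big)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:large}
If $\eta$ is a sufficiently small absolute constant, there is no blocking random field $(M,\pi)$ such that $M_0$ and $\pi_0$ are regular and $\Ex M_0\ge1/2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put an invariant measure on the closure of the set of translates of our coloring. One of the two colors gives a $\{0,1\}$-valued random field $\xi$ with $\Ex\xi_0\ge1/2$ and $\prod\xi_{y_j}=0$ on all copies. Apply Lemma \ref{lem:enlarge}, and put $M_y=\Ex[\xi_y|\cI(H)]$. Then $M_0$ is regular.

On almost every $H$-ergodic component, $M_y$ is the mean of $\xi_y$. By Proposition \ref{prop:small}(a), $\int\bigotimes\xi_{y_j}\,d\lambda_U=0$ for each copy $y_j=x+Uk_j$. By (c), the family $(M_y,\pi(\xi_y))_y$ is blocking. So $(M_y)_y$ almost surely lies in the projection of the compact, translation-invariant set of blocking families. Lift its law to that set and average over translations. This gives a blocking random field $(M,\pi)$ in which the law of $M$ is unchanged.

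Apply Lemma \ref{lem:enlarge} to $(M,\pi)$. The function $M_0$ stays regular, so each $M_y$ is constant on the $H$-ergodic components. On each component, integrate \eqref{eq:block} against $\lambda_U$. By (a) and (b), the field $(M_y,\Ex[\pi_y|\cI(H)])_y$ is blocking. Both of its parts are regular, contrary to Proposition \ref{prop:large}.
\end{proof}

Both propositions use the following perturbations. Identify $V$ isometrically with $\cR[i]^{n/2}$, and suppose that $U$ maps into the real part $\cR^{n/2}$. For an $(n/2)\times d$ matrix $A$ over $\fo_1$, put
\[
U(A)=U\sqrt{I-A^{\mathsf T}A}+iA .
\]
This is a linear isometry, and so is $\zeta U(A)$ for any $\zeta\in\cR[i]$ with $|\zeta|=1$. An \emph{average over $A$} will mean an ultralimit of F\o lner averages. The limits of couplings below have fixed marginals, so they converge on tensor products of bounded measurable functions.

\subsection{Infinitesimal scales}\label{sec:small}

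In this section we prove Proposition \ref{prop:small}. Write $\cZ_s=\cZ_s(H)$ and $\cZ_\infty=\bigvee_s\cZ_s$. Choose positive elements $\epsilon_1<\epsilon_2<\cdots$ that are cofinal in $\fh$. Since $\fh$ is closed under square roots of positive elements, the $F$-spaces $\epsilon_NH$ increase to $H$.

Given $U$, identify $V$ with $\cR[i]^{n/2}$ as above. For $1\le g\le N$, let
\[
\zeta_{N,g}=\frac{1+ig\epsilon_N}{1-ig\epsilon_N},\qquad H_{N,g}=i\zeta_{N,g}\fh^{n/2}.
\]
For $g\ne g'$, the imaginary part of $\zeta_{N,g}/\zeta_{N,g'}$ has the order of $\epsilon_N$. Hence
\begin{equation}\label{eq:span}
H_{N,g}+H_{N,g'}\supset\epsilon_NH .
\end{equation}
Split $\cR^{n/2}$ into coordinate planes, and let $\Omega_b$ rotate each of them through the fraction $1/p_b$ of a full turn, where $p_b$ is the $b$th odd prime. The corresponding roots of unity are linearly independent over $\mathbb Q$, and so over $F$. Every nontrivial $F$-linear combination of the $\Omega_b$ is therefore a bijection of $\fh^{n/2}$.

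For a matrix $A$ over $\fh$, put
\[
v(g,b,A)=\zeta_{N,g}U(\Omega_bA)-U=i\zeta_{N,g}\Omega_bA+v_0(g,A).
\]
The point of this choice is that the nonlinear term $v_0$ does not depend on $b$. Let $\Av_N$ denote the average over $g,b\le N$ and over $A$. Define $\lambda=\lambda_U$ by
\[
\int\bigotimes f_j\,d\lambda=\lim_{N\to\cU}\Av_N\Phi(v(g,b,A)),\qquad\text{where }\ \Phi(v)=\int\prod_jT_{vk_j}f_j\,d\mu .
\]
This satisfies (a).

Let $\mathbf X$ be the ultrapower of $X$, on which the ultrapower $\bH$ of $H$ acts ergodically. We write $\bZ_s=\cZ_s(\bH)$, so that $\cZ_s\subset\bZ_s$. Let $\bH'$ be the ultraproduct of the groups $\epsilon_NH$; it contains $H$. For a sequence $\mathbf g=(g_N)$, let $\bH_{\mathbf g}$ be the ultraproduct of the groups $H_{N,g_N}$.

\begin{lemma}\label{lem:control}
If $f_1,\dots,f_m$ are bounded and $\Ex[f_j|\cZ_\infty]=0$ for some $j$, then $\int\bigotimes f_j\,d\lambda=0$.
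\end{lemma}

\begin{proof}
The order of the points plays no role, so suppose that $j=m$ and that all functions take values in $[-1,1]$. We first claim that, for every $t$,
\begin{equation}\label{eq:local}
\lim_{N\to\cU}\frac1N\sum_{g\le N}\|f_m\|_{t,H_{N,g}}=0 .
\end{equation}
Otherwise there are $c>0$ and arbitrarily many sequences $\mathbf g$, pairwise distinct in $\cU$-almost every term, with $\|f_m\|_{t,\bH_{\mathbf g}}\ge c$. By \eqref{eq:span}, any two of the groups $\bH_{\mathbf g}$ have a sum containing $H$, along which all seminorms of $f_m$ vanish. By \eqref{eq:orth}, the projections of $f_m$ onto the factors $\cZ_{t-1}(\bH_{\mathbf g})$ are pairwise orthogonal. Each has norm at least $c^{2^t}$, contrary to Bessel's inequality.

Now fix $L$ and a block of $L$ values of $b$. For a word $w\in[m]^L$ indexed by the block, let
\[
q(w)=i\zeta_{N,g}\sum_b\Omega_bAk_{w_b}.
\]
Let $\cY$ be the set of words containing the letter $m$ exactly once, so that $|\cY|=L(m-1)^{L-1}$. For $w\in\cY$, let $w^j$ be obtained by changing that letter to $j$. Put $f_j'=T_{v_0(g,A)(k_j-k_m)}f_j$. If $w_b=m$, then translation invariance gives
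\[
\Phi(v(g,b,A))=\int T_{q(w)}f_m\prod_{j<m}T_{q(w^j)}f'_j\,d\mu .
\]
Average this over $w\in\cY$. At a given point of $X$, the integrand is a multilinear function of the $(m-1)^{L+1}$ numbers $T_{q(w')}f'_j$, where $j<m$ and $w'\in[m-1]^L$. Its modulus is maximized when all these numbers are $\pm1$. So there is a fixed set $\mathcal S\subset\{\pm1\}^{\cY}$, with $\log|\mathcal S|\le m^2|\cY|/L$, such that
\begin{equation}\label{eq:max}
\Big|\frac1L\sum_b\Phi(v(g,b,A))\Big|\le\int\max_{\sigma\in\mathcal S}\frac1{|\cY|}\sum_{w\in\cY}\sigma_wT_{q(w)}f_m\,d\mu .
\end{equation}

For $w\ne w'$, the homomorphism $A\mapsto q(w)-q(w')$ maps onto $H_{N,g}$, by the choice of the $\Omega_b$. By (E2) and \eqref{eq:local}, every nonempty product of the functions $T_{q(w)}f_m$ with distinct words has mean $o(1)$ over $g$, $A$ and $X$, uniformly in the block. Since $e^{\alpha u}\le\cosh\alpha+u\sinh\alpha$ for $|u|\le1$, the mean of $\exp(\alpha\sum_w\sigma_wT_{q(w)}f_m)$ is at most $e^{\alpha^2|\cY|/2}+o(1)$. Summing over $\mathcal S$ and using Jensen's inequality, we find that the mean of \eqref{eq:max} is at most $m^2/(\alpha L)+\alpha/2+o(1)$. Take $\alpha=m/\sqrt L$ and average over consecutive blocks. This gives $|\int\bigotimes f_j\,d\lambda|\le2m/\sqrt L$, and $L$ is arbitrary.
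\end{proof}

We next identify linear relations that frequencies must satisfy in order to contribute to $\lambda$.

\begin{lemma}\label{lem:symbol}
For each $s\ge1$, there is an injective homomorphism $\iota$ from $\Gamma_s$ into an $F$-vector space, not depending on $U$, with the following property. If $f_j\in L_{\chi_j}$ are bounded and $\int\bigotimes f_j\,d\lambda\ne0$, then
\begin{equation}\label{eq:rel}
\sum_jP^{-2^j}j^t\,\iota(\chi_j)=0\qquad\text{for }0\le t<d .
\end{equation}
\end{lemma}

\begin{proof}
The homomorphisms from an $F$-space to any abelian group form an $F$-space, with scalars acting on the argument.

Let $s=1$, and let $\iota$ be the inclusion of the eigenvalues in the dual of $H$. Then $\Phi$ is a constant multiple of the character $\xi(v)=\prod\chi_j(vk_j)$ of $H^d$. If \eqref{eq:rel} fails, $\xi$ is nontrivial on $(\epsilon_NH)^d$ for large $N$. By \eqref{eq:span}, it is nontrivial on $H_{N,g}^d$ for all but at most one $g$. For these $g$, the characters $A\mapsto\xi(i\zeta_{N,g}\Omega_bA)$ with $b\le N$ are distinct, hence orthonormal. So $|\Av_N\xi|\le N^{-1}+N^{-1/2}$, and the integral vanishes.

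Now let $s\ge2$. We work in $\mathbf X$.

\smallskip\noindent\emph{Derivatives.} Let $\cA$ be an $\bH$-invariant $\sigma$-algebra. Say that a function $\psi$ of modulus $1$ has \emph{type $t$ over $\cA$} if $\psi^{[t]}$ is a function of the $\cA$-coordinates. This has two consequences.

First, $\psi$ is measurable with respect to $\cA\vee\bZ_{t-1}$. To see this, write $\psi(x_0)$ as $\psi^{[t]}$ divided by its other factors, approximate $\psi^{[t]}$ by sums of tensor products of $\cA$-measurable functions, and condition on $x_0$. Each term becomes an $\cA$-measurable function times a dual function.

Second, $\partial_a\psi$ has type $t-1$ over $\cA$ for every $a\in\bH$. Indeed, applying $T_a$ to one half of the cube preserves the cubic measure. So $(\partial_a\psi)^{[t-1]}\otimes1$ is a function of the $\cA$-coordinates of both halves. Now condition on the first half. This projects functions on the second half onto the invariant functions, and by the mean ergodic theorem that projection preserves dependence on the $\cA$-coordinates alone.

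Let $\cA_t$ be generated by all $\bH$-translates of $\cZ_t$, so that $\cA_t\subset\bZ_t$. By (E3), if $\chi\in\Gamma_t$ then $\psi_\chi$ has type $t+1$ over $\cA_{t-1}$. Thus $\partial_a\psi_\chi$ is $\bZ_{t-1}$-measurable, and so $\cA_t\subset\cZ_t\vee\bZ_{t-1}$. It follows that
\[
\cL:=\cZ_{s-1}\vee\bZ_{s-2}=\cA_{s-1}\vee\bZ_{s-2}
\]
is $\bH$-invariant. Also, $\partial_a\partial_{a'}\psi_\chi$ is $\cL$-measurable for $\chi\in\Gamma_s$ and $a,a'\in\bH$.

\smallskip\noindent\emph{The map $\iota$.} Consider the group of measurable functions of modulus $1$ on $\mathbf X$, modulo the $\cL$-measurable ones. Let $[\chi,a]$ be the class of $\partial_a\psi_\chi$. It is additive in $a$, because $\partial_{a+a'}\psi=\partial_a\psi\cdot\partial_{a'}\psi\cdot\partial_a\partial_{a'}\psi$. It is additive in $\chi$, because $\psi_\chi\psi_{\chi'}/\psi_{\chi+\chi'}$ is $\cZ_{s-1}$-measurable. Let $\iota(\chi)$ be the homomorphism $a\mapsto[\chi,a]$ on the $F$-space $\bH'$.

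If $\chi\ne0$, then $\|\psi_\chi\|_{s,H}=0$. By (E1) and a diagonal argument, there are $a_N\in\epsilon_NH$ such that $\|T_{a_N}\psi_\chi\cdot f\|_{s-1,H}\to0$ for all $f$ in a countable set of bounded functions that is dense in $L^2(X)$. For $a=(a_N)\in\bH'$, the function $T_a\psi_\chi$ is then orthogonal to everything measurable with respect to $X$ and $\bZ_{s-2}$ together. So it is not $\psi_\chi$ times an $\cL$-measurable function. Hence $\iota$ is injective.

\smallskip\noindent\emph{The relation.} We may assume $\sum\chi_j=0$, since otherwise $\Phi$ vanishes identically. Extend $\Phi$ to $\bH^d$ by ultralimits. For $v\in\bH^d$, put $\psi=\prod_j\partial_{vk_j}\psi_{\chi_j}$. Then $\prod T_{vk_j}f_j$ is $\psi$ times an $\cL$-measurable function. All derivatives of $\psi$ are $\cL$-measurable, so $\bar\psi\,\Ex[\psi|\cL]$ is invariant, hence constant. If $\Phi(v)\ne0$, this constant is nonzero and $\psi$ is $\cL$-measurable. In other words, $\Phi$ is supported on the subgroup
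\[
\mathcal K=\Big\{v\in\bH^d:\sum_j[\chi_j,vk_j]=0\Big\}.
\]

Suppose that $\int\bigotimes f_j\,d\lambda\ne0$. For some $c>0$ and $\cU$-almost all $N$, we have $|\Phi|\ge c$ on a set of $\Av_N$-measure at least $c$. By Cauchy--Schwarz, there are at least two values of $g$ for which we can find $b\ne b'$ such that the set
\[
S=\{A:|\Phi(v(g,b,A))|\ge c\text{ and }|\Phi(v(g,b',A))|\ge c\}
\]
has density at least $c^2/8$. At most $8/c^2$ translates of $S-S$ cover all matrices over $\fh$. Moreover,
\[
A\mapsto v(g,b,A)-v(g,b',A)=i\zeta_{N,g}(\Omega_b-\Omega_{b'})A
\]
is an isomorphism onto $H_{N,g}^d$. Passing to the ultraproduct, we see that $\mathcal K\cap\bH_{\mathbf g}^d$ has finite index in $\bH_{\mathbf g}^d$, for two sequences $\mathbf g$ that differ in $\cU$-almost every term. These groups are divisible, so $\mathcal K$ contains both. By \eqref{eq:span}, it contains $(\bH')^d$. Taking $v$ with a single nonzero column gives \eqref{eq:rel}.
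\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
For each $s$, fix a basis of the $F$-span of $\iota(\Gamma_s)$. Let $\deg\chi$ be the largest degree in $P$ of a coordinate of $\iota(\chi)$, with $\deg0=-\infty$. The $\chi$ with $\deg\chi<r$ form a subgroup, so the corresponding spaces $L_\chi$ add up to $L^2$ of a $\sigma$-algebra $\cZ_{s,r}$. These increase to $\cZ_s$ as $r\to\infty$. Since $\iota$ is injective, they decrease to $\cZ_{s,-\infty}:=\cZ_{s-1}$ as $r\to-\infty$.

Any $d$ of the vectors $(1,j,\dots,j^{d-1})$ are linearly independent. Comparing leading coefficients in \eqref{eq:rel}, we find the following.
\begin{itemize}
\item[($\dagger$)] If $f_j\in L_{\chi_j}$ are bounded, and $\max_j(\deg\chi_j-2^j)$ is finite and attained at most $d$ times, then $\int\bigotimes f_j\,d\lambda=0$.
\end{itemize}
Let $|I|\le d$ and $r\in\Z\cup\{-\infty\}$. Let $f_1,\dots,f_m$ be bounded, with $f_j$ being $\cZ_{s,r+2^j}$-measurable for $j\notin I$, and with $\Ex[f_i|\cZ_{s,r+2^i}]=0$ for some $i\in I$. We claim that $\int\bigotimes f_j\,d\lambda=0$.

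By Lemma \ref{lem:control} and martingale convergence, we may assume that all the functions are $\cZ_t$-measurable for some $t\ge s$. If $t>s$, only those indexed by $I$ have nonzero frequencies in $\Gamma_t$. So ($\dagger$) lets us replace them by their conditional expectations on $\cZ_{t-1}$. When $t=s$, expand every function into frequencies. In each term the maximum in ($\dagger$) is finite and attained only within $I$. This proves the claim, and the case $s=1$, $r=-\infty$ is (b).

Define
\[
\pi(f)(c)=\sum_{s\ge1}\ \sum_{r\equiv c\ (\mathrm{mod}\ Q)}\int\Big(\varphi(\Ex[f|\cZ_{s,r+1}])-\varphi(\Ex[f|\cZ_{s,r}])\Big)\,d\mu .
\]
The terms are nonnegative and their total telescopes to at most $1/e$, so $\pi(f)\in\Sigma$.

On the $j$th coordinate of $(X^m,\lambda)$, take the filtration that starts with the trivial $\sigma$-algebra and runs through $\cZ_{s,r+2^j}$, for $1\le s\le S$ and $|r|\le S'$, in lexicographic order. By the claim, these filtrations satisfy ($\star$). Apply Lemma \ref{lem:steer}(i) to the conditional expectations of the $f_j$ at the final time. By superadditivity, the steps within the blocks cost at most the error term in (c). The costs of the $S$ steps that enter a block tend to zero as $S'\to\infty$, by martingale convergence. Let $S'\to\infty$, then let $S\to\infty$, and apply Lemma \ref{lem:control}. This proves (c).
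\end{proof}

\subsection{The remaining scales}\label{sec:large}

In this section we prove Proposition \ref{prop:large}. Suppose that such a field exists, and let $(X,\mu)$ be its probability space. Write $M^{(r)}=\Ex[M_0|\cG_r]$ and $\cB_j=\cG_{1+2^j}$.

Let $J_1,\dots,J_{101}:\cR^d\to\cR^{n/2}$ be coordinate embeddings with orthogonal ranges. For $a\ne b$, the map $U_{ab}=(J_a-J_b)/\sqrt2$ is an isometry. Put $\zeta_g=(1+ig)/(1-ig)$. Let $\lambda$ be the ultralimit, as $N\to\infty$, of the average of
\[
\big(T_{\zeta_gU_{ab}(A)k_1},\dots,T_{\zeta_gU_{ab}(A)k_m}\big)_*\mu
\]
over $g\le N$, over $a\ne b$, and over matrices $A$ with entries in $\fo_1$. The inequality \eqref{eq:block}, with $M_0$ and $\pi_0$ evaluated on the $m$ coordinates, holds $\lambda$-almost surely.

On the $j$th coordinate, take the filtration $\cG^j_s=\cG_{s+1+2^j}$ for $s\ge0$. On $\cG^j_0=\cB_j$, translation by $\zeta_gU_{ab}(A)k_j$ agrees with translation by
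\[
t_j=t_j(g,a,b)=\zeta_gU_{ab}k_j .
\]
Note that $t_j\in V_{2^j}$, so $T_{t_j}$ fixes every $\cB_{j-1}$-measurable function.

\begin{lemma}\label{lem:star}
These filtrations satisfy $(\star)$ under $\lambda$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_m$ be as in ($\star$), with $\Ex[g_l|\cG_r]=0$, where $l\in I$ and $r=s+1+2^l$. Choose $\beta\in\mathbb Q^d$ such that $\beta\cdot(1,j,\dots,j^{d-1})$ is $1$ for $j=l$ and $0$ for the other $j\in I$.

The average over $A$ is invariant under $A\mapsto A+u\beta^{\mathsf T}$, for $u\in\fo_{s+1}^{n/2}$. This substitution changes $\sqrt{I-A^{\mathsf T}A}$ by a matrix over $\fo_{s+2}$. It therefore leaves all factors unchanged except the $l$th, which is translated by $i\zeta_gP^{-2^l}u$. By the mean ergodic theorem, for each $g$ we may replace $g_l$ by its projection onto $\cI(i\zeta_g\fo_r^{n/2})$. Any two of these groups have sum $V_r$, so the projections are pairwise orthogonal by \eqref{eq:orth} with $t=1$. Their norms tend to zero as $g\to\infty$, and the lemma follows.
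\end{proof}

At its own scale $|k_j|$, the $j$th point moves on a sphere and ($\star$) is not available. The next lemma handles this, and it is the only place where the density $1/2$ is needed.

\begin{lemma}\label{lem:alive}
With $\lambda$-probability at least $1/25$, we have $M^{(1+2^j)}(x_j)\ge1/100$ for all $j$.
\end{lemma}

\begin{proof}
It is enough to prove the bound for fixed $g$ and random $a\ne b$. Let $D_j\subset X$ be the event that $j$ is the first index in $[m]$ with $M^{(1+2^j)}<1/100$. Let $B$ be the event that there is no such index, and let $p=\mu(B)$. The integral of $M_0$ over the complement of $B$ is at most $1/100$, so $p\ge0.49$.

If $x\in B$ and $M^{(1+2^j)}(T_{t_j}x)<1/100$, then $T_{t_j}x\in D_j$, since $T_{t_j}$ fixes $\cB_{j-1}$. So the probability in question is at least
\[
p-\sum_j\langle w_j,\sigma_j1_{D_j}\rangle,
\]
where $w_j=\Ex[1_B|\cB_j]$ and $\sigma_j$ is the average of $T_{t_j}$ over $a\ne b$.

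With $Y=\sum_aT_{\zeta_gJ_ak_j/\sqrt2}$, we have $\sigma_j=(YY^*-101)/(101\cdot100)$. Thus $\Lambda_j=1-\sigma_j$ is self-adjoint, satisfies $0\le\Lambda_j\le1.01$, and annihilates $\cB_{j-1}$-measurable functions. Put $u_j=w_j-w_{j-1}$ and $u'_j=1_{D_j}-\Ex[1_{D_j}|\cB_{j-1}]$. Since $w_j$ vanishes on $D_j$,
\[
\langle w_j,\sigma_j1_{D_j}\rangle=-\langle u_j,\Lambda_ju_j'\rangle\le\tfrac14\langle u_j-u'_j,\Lambda_j(u_j-u_j')\rangle\le\tfrac{1.01}4\|u_j-u'_j\|_2^2 .
\]
We have $\sum\|u_j\|_2^2\le1/4$, $\|u'_j\|_2^2\le\mu(D_j)$ and $\langle u_j,u'_j\rangle\ge-\mu(D_j)$. Hence $\sum\|u_j-u_j'\|_2^2\le1/4+3(1-p)\le1.78$. The probability is at least $0.49-0.45=1/25$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
For $0\le j\le m$ and $c\in\Z_Q$, define
\[
\Pi_j(c)=\Ex[\pi_0(c)|\cB_j]+\sum_{\substack{r\ge1+2^j\\ r\equiv c\ (\mathrm{mod}\ Q)}}\Ex\big[\varphi(M^{(r+1)})-\varphi(M^{(r)})\,\big|\,\cB_j\big].
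\]
This is a nonnegative supermartingale with $\|\Pi_j\|_1\le1/2+1/e<1$. For fixed $g,a,b$, the vector $\widetilde\Pi_j=T_{t_j}\Pi_j$ is $\cB_j$-measurable, and it has the same conditional law as $\Pi_j$ given $\cB_{j-1}$. Put $z^c_j=\Pi_j(c+2^j)(x_j)$. Lemma \ref{lem:coll}, averaged over $g,a,b$, gives
\begin{equation}\label{eq:few}
\int\sum_ce_6(z^c)\,d\lambda\le C .
\end{equation}

Fix $S$. On the $j$th coordinate, replace $M_0$ and $\pi_0$ by their conditional expectations on $\cG^j_S$. By regularity, \eqref{eq:block} still holds up to an additive error that tends to zero in $L^1(\lambda)$ as $S\to\infty$. By Lemma \ref{lem:star}, we can apply Lemma \ref{lem:steer} with $f_j=M^{(S+1+2^j)}(x_j)$. Multiply \eqref{eq:block} by the resulting $\theta$ and condition on $\cF_0$. Bound the left side below by (i) and the right side above by (ii). Then group the steps $s$ according to $s+1$ modulo $Q$, use superadditivity, and let $S\to\infty$. Writing $\bar M_j=M^{(1+2^j)}(x_j)$, we obtain
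\[
\prod_j\bar M_j\le\eta\sum_c\Psi(\bar M,z^c)\qquad\lambda\text{-almost surely.}
\]
On the event in Lemma \ref{lem:alive}, dividing by the left side gives $1\le10^{12}\eta\sum_ce_6(z^c)$. By \eqref{eq:few}, it follows that $1/25\le10^{12}C\eta$. Since $C$ depends on none of $m$, $d$ and $\eta$, this is false for a sufficiently small absolute constant $\eta$. This proves Proposition \ref{prop:large}, and with it Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ca} K. Cantwell, Finite Euclidean Ramsey theory, \emph{J. Combin. Theory Ser. A} 73 (1996), 273--285.
\bibitem{CF} D. Conlon and J. Fox, Lines in Euclidean Ramsey theory, \emph{Discrete Comput. Geom.} 61 (2019), 218--225.
\bibitem{CMXZ} G. Currier, P. Mody, Z. Xie and J. Zhang, Improved bounds for lines and $1$-separated sets in Euclidean Ramsey theory, arXiv:2606.17194.
\bibitem{CMY} G. Currier, K. Moore and C. H. Yip, Any two-coloring of the plane contains monochromatic 3-term arithmetic progressions, \emph{Combinatorica} 44 (2024).
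\bibitem{Da} J. Davies, Measurable obstructions for unmeasurable colourings, arXiv:2610.12301.
\bibitem{DM} C. Dellacherie and P.-A. Meyer, \emph{Probabilities and Potential B}, North-Holland, 1982.
\bibitem{E73} P. Erd\H{o}s, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer and E. G. Straus, Euclidean Ramsey theorems I, \emph{J. Combin. Theory Ser. A} 14 (1973), 341--363.
\bibitem{E75} P. Erd\H{o}s, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer and E. G. Straus, Euclidean Ramsey theorems II, in \emph{Infinite and Finite Sets}, North-Holland, 1975, 529--557.
\bibitem{GY} P. Gopalan and A. Yehudayoff, Inequalities and tail bounds for elementary symmetric polynomial with applications, arXiv:1402.3543.
\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, \emph{Ann. of Math.} 176 (2012), 1231--1372.
\bibitem{HHL} R. Hoff, G. Hu and Y. Liu, Euclidean Ramsey theory for lines and finite configurations, arXiv:2611.14131.
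\bibitem{Ho} B. Host, Ergodic seminorms for commuting transformations and applications, \emph{Studia Math.} 195 (2009), 31--49.
\bibitem{HK} B. Host and B. Kra, Nonconventional ergodic averages and nilmanifolds, \emph{Ann. of Math.} 161 (2005), 397--488.
\bibitem{JST} A. Jamneshan, O. Shalom and T. Tao, Polynomial towers and inverse Gowers theory for bounded-exponent groups, arXiv:2601.00961.
\bibitem{KT} J. Katz and L. Trevisan, On the efficiency of local decoding procedures for error-correcting codes, \emph{Proc. 32nd STOC} (2000), 80--86.
\bibitem{OAI} OpenAI, The Euclidean plane is not five-colorable, preprint, September 2026.
\bibitem{Sz} B. Szegedy, On higher order Fourier analysis, arXiv:1203.2260.
\bibitem{TZ} T. Tao and T. Ziegler, Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors, \emph{Discrete Analysis} 2016:13.
\end{thebibliography}

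\end{document}
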